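\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\rmax}{\operatorname{r_{max}}}
\newcommand{\rgen}{\operatorname{r_{gen}}}

\begin{document}

\title[Maximum rank equals generic rank in many formats]{Maximum rank equals generic rank\\in many tensor formats of high order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex tensor of high order, with large and nearly equal sides, has rank at most $\lceil (N+s+2)/D\rceil$. Here $N$ is the number of its entries, $s$ the dimension of its symmetry group, and $D$ the number of parameters of a rank one tensor. For each large $n$, it follows that the maximum rank in $(\C^n)^{\otimes k}$ is \emph{exactly} the generic rank $\lceil n^k/(kn-k+1)\rceil$ for more than a quarter of all orders $k$, and exceeds it by at most one for all large $k$.
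\end{abstract}

\maketitle

\section{Introduction}

This paper is about the least number $\rmax$ of rank one summands that suffices for \emph{every} complex tensor of a given format $n_1\times\cdots\times n_k$. Let $\rgen$ be the rank of a general tensor, and set
\[
N:=n_1\cdots n_k\;,\qquad D:=n_1+\cdots+n_k-k+1\;.
\]
A count of parameters gives $\rmax\ge\rgen\ge\lceil N/D\rceil$. The problem is how much more the special tensors require.

Small cases suggest that they require considerably more. In the symmetric version of the problem, De Paris \cite{D1} proved that ten fifth powers suffice for all ternary quintics. Ten may be needed \cite{BuT}, although the generic rank is seven. For ternary forms of large degree the ratio of the two ranks tends to $3/2$ \cite{D2}, as it does for $2\times n\times n$ tensors. Few other exact values of $\rmax$ are known (see \cite{BFZ}). The general upper bound is $\rmax\le 2\rgen$ \cite{BT}, slightly improved in \cite{BHMT}. Recently Buczy\'nski and Micha{\l}ek \cite{BM} showed that in order three the two ranks have the same leading term; for instance, $\rmax=n^2/3+O(n^{3/2})$ in format $n\times n\times n$. For a different notion of rank, given by powers of forms of high degree, Brosch and Shapiro \cite{BS} proved that the maximum and generic values coincide.

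Here we show that, in high order, the excess over the parameter count is controlled by symmetry. For a tensor $f\ne0$, let $s(f)$ be the dimension of the stabilizer of the line $\C f$ in $\prod_j\operatorname{PGL}_{n_j}$. There are absolute constants $k_0,n_0$ such that, if
\begin{equation}\label{Range}
k\ge k_0\;,\qquad n:=\min_j n_j\ge n_0\;,\qquad N\le n^{k+2}\;,
\end{equation}
then every $f\neq 0$ satisfies
\begin{equation}\label{Main}
\rk f\le\left\lceil\frac{N+s(f)+2}{D}\right\rceil\;.
\end{equation}
From this we obtain the exact value
\begin{equation}\label{Exact}
\rmax=\rgen=\lceil N/D\rceil
\end{equation}
in two families of formats. For each $n\ge n_0$, it holds in $(\C^n)^{\otimes k}$ for a set of orders $k$ of lower density greater than $1/4$, and $\rmax\le\lceil N/D\rceil+1$ for all $k\ge n^{11}$. For each $k\ge k_0$, it holds for almost all formats $a\times n\times\cdots\times n$ with $n\le a\le n^3$. Moreover, for each $k\ge k_0$ and all large $n$, no tensor in $(\C^n)^{\otimes k}$ with finite stabilizer exceeds the generic rank. The constants $k_0,n_0$ are very large. Low orders, and the Waring rank of forms, are not covered.

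Let us outline the argument. The starting point of \cite{BM} and \cite{BS} is that if $r$ summands add up to zero and their tangent spaces span everything, then $\rmax\le r$. Such an identity can be moved by $\prod_j\operatorname{GL}_{n_j}$, and the parameters of that motion are lost. To recover them, we let the group act on $f$ and treat the group element as an unknown. The resulting equations can be solved if the summands contain enough general constants. But each free constant is again a lost parameter.

We therefore make a small part of the decomposition \emph{compute} the constants that the rest needs. They are all powers of one number, obtained by repeated squaring, with exponents so far apart that they behave as independent general numbers. This costs two parameters, which account for the $2$ in \eqref{Main}. Encoding arithmetic in configurations goes back to von Staudt and Mn\"ev \cite{M}, and Shitov \cite{S} did it for tensor rank. Replacing general constants by iterated squares is a known device in complexity theory (see \cite{K}). What we need in addition is an encoding that loses no parameters.

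Section~\ref{Anc} contains general position results, among them a relative form of the stationarity argument of {\AA}dlandsvik \cite{A} and Blomenhofer and Casarotti \cite{BC}. The encoding is built in Section~\ref{Rigid}. The results announced above are Propositions~\ref{Decomp} and~\ref{Bound}.

\section{Standing Notation}

We assume \eqref{Range} throughout, and set
\[
\Lambda:=n^{k/1000}\;,\qquad e:=\lfloor k/100\rfloor\;.
\]
Since $D\le kn^3$, for any absolute constant $C$ we can choose $k_0,n_0$ so that
\begin{equation}\label{Large}
C^kD^C\le\Lambda\;.
\end{equation}
We use this without further mention, for finitely many values of $C$.

We write $A_j=\C^{\Omega_j}$ with $|\Omega_j|=n_j$, and regard $E:=\bigotimes_jA_j$ as the space of functions on $\Omega:=\prod_j\Omega_j$. The indices $j$ are called \emph{places} and the elements of $\Omega$ \emph{positions}. Distances are Hamming distances, and $1_B$ is the indicator function of $B$. The \emph{star} of $B\subseteq\Omega$ is the set of positions at distance at most one from $B$. A \emph{box} is a product $B=\prod_jB_j$ of nonempty \emph{sides} $B_j$. Its star is the disjoint union of $B$ and its \emph{sheets}: the sheet $(j,x)$, for $x\notin B_j$, is obtained by replacing $B_j$ with $\{x\}$.

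Let $G:=\prod_j\operatorname{GL}(A_j)$, and let $\g$ be the image of its Lie algebra in $\operatorname{End}E$. Then
\[
\dim\g=1+\sum_j(n_j^2-1)\le D^2\;,\qquad \dim\g f=\dim\g-s(f)\;.
\]

A \emph{point} is a tensor $p=\bigotimes_jp_j\ne0$. Its tangent space $T_p$ has dimension $D$ and consists of the tensors
\begin{equation}\label{Tan}
\sum_jp_1\otimes\cdots\otimes v_j\otimes\cdots\otimes p_k\;,\qquad v_j\in A_j\;.
\end{equation}
These are supported in the star of the support of $p$. A \emph{configuration} $Z$ is a finite family of points. We denote their sum by $\sigma(Z)$ and set $T_Z:=\sum_{p\in Z}T_p$. A \emph{relation} of $Z$ is a family of \emph{components} $F_p\in T_p$ with $\sum_pF_p=0$. The \emph{defect}
\[
\df Z:=|Z|D-\dim T_Z
\]
is the dimension of the space of relations.

\begin{rem}\label{Degree}
A function on a box has \emph{degree} at most $d$ if it is a sum of functions of at most $d$ coordinates each. Suppose such a function $F$ vanishes on a nonempty subset that is equidistributed on every $2d$ coordinates. Then $F=0$, because $|F|^2$ has the same mean on the subset as on the box.
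\end{rem}

\begin{rem}\label{Fourier}
Let $\Gamma$ be a finite $\F_2$-vector space. Suppose that in each place $j$ there is a finite alphabet, whose letters $a$ carry labels $\lambda_j(a)\in\Gamma$ and vectors $w_{j,a}\in A_j$. For a word $c=(c_1,\ldots,c_k)$ let $\lambda(c):=\sum_j\lambda_j(c_j)$. With $\chi$ running over the characters of $\Gamma$, we have
\begin{equation}\label{Orbit}
\sum_\chi p_\chi=\sum_{\lambda(c)=0}\ \bigotimes_jw_{j,c_j}\;,\qquad\text{where }\
p_\chi:=\frac1{|\Gamma|}\bigotimes_j\sum_a\chi(\lambda_j(a))\,w_{j,a}\;.
\end{equation}
\end{rem}

\begin{rem}\label{Sheets}
Let $B$ be a box, and let $\lambda_j:B_j\to\Gamma$ be maps such that every fibre of $\lambda=\sum_j\lambda_j$ is nonempty and equidistributed on every two coordinates. Let $p_\chi=\bigotimes_jp_{\chi,j}$, with $p_{\chi,j}=\chi\circ\lambda_j$ on $B_j$. Take $F_\chi\in T_{p_\chi}$, and suppose that $F:=\sum_\chi F_\chi$ vanishes on $B$.

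On $B$ we have $F_\chi=(\chi\circ\lambda)\ell_\chi$, with $\ell_\chi$ of degree at most one. By Remark~\ref{Degree}, $\sum_\chi\chi(\gamma)\ell_\chi=0$ for every $\gamma\in\Gamma$, so all the $\ell_\chi$ vanish. Hence $F_\chi$ can be written as in \eqref{Tan}, with vectors $v_{\chi,j}$ that vanish on $B_j$. On the sheet $(j,x)$ we then have
\[
F(c)=\Phi_{j,x}\Big(\sum_{i\ne j}\lambda_i(c_i)\Big)\;,\qquad \Phi_{j,x}:=\sum_\chi v_{\chi,j}(x)\,\chi\;,
\]
and every element of $\Gamma$ occurs as an argument. If all the $\Phi_{j,x}$ vanish, so do all the $F_\chi$. In particular, the configuration $(p_\chi)$ has defect zero.
\end{rem}

\section{Ancillary Lemmas on General Position and Symmetry}\label{Anc}

In this section $\Omega_j=\{1,\ldots,n_j\}$.

\begin{rem}\label{Borel}
Let $R,T\subseteq E$ be subspaces, and let $\rho$ be the dimension of $R\cap gT$ for general $g\in G$. The closure of the orbit of $R$ in the Grassmannian contains a Borel-fixed subspace. This is the space of functions that vanish on a set $U\subseteq\Omega$, which is closed under decreasing coordinates and has $N-\dim R$ elements. Let $I$ be a set of $\dim T$ positions such that restriction to $I$ is injective on $T$. By semicontinuity,
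\begin{equation}\label{Perm}
\dim T-\rho\ge|\pi I\cap U|
\end{equation}
for every tuple $\pi$ of permutations of the sets $\Omega_j$. Averaging over $\pi$ shows, in particular, that $\rho=0$ if $\dim R\cdot\dim T<N$.
\end{rem}

In the next two lemmas, $O$ is a nonempty configuration of defect zero, supported in $\{1,\ldots,m\}^k$ with $m\le n/2$. We set $t:=|O|D$ and $\omega:=2^{-k}/(kD^2)$.

\begin{lemma}\label{Strict}
Let $R\subseteq E$ have codimension $\beta N$. If $\dim(R\cap gT_O)\ge\rho>0$ for general $g$, then $1-\beta\ge\omega$ and $\rho\le t(1-\beta-\beta\omega)$.
\end{lemma}
\begin{proof}
Take $U$ and $I$ as in Remark~\ref{Borel}. Since $\rho>0$, some position $c\in I$ lies outside $U$, and so do all positions above it. At most one coordinate of $c$ exceeds $m$. Hence $1-\beta\ge2^{-k}/D\ge\omega$.

Let $b_i$ be the density of $U$ on a random coordinate line of direction $i$. The Efron--Stein inequality gives $\beta(1-\beta)\le\sum_i\mathbb E\,b_i(1-b_i)$. Choose $i$ with the largest summand. Among the first $m$ positions of such a line, $U$ has density at least $\min(1,2b_i)\ge b_i+b_i(1-b_i)$. So the density $\beta'$ of $U$ in $\{c_i\le m\}$ is at least $\beta+\beta(1-\beta)/k$.

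The space $T_O$ is the direct sum of its parts supported in $\{1,\ldots,m\}^k$ and in the sheets of that box. As the defect is zero, each sheet contributes dimension $|O|$. Thus for every $x>m$, a fraction $1/D$ of the positions of $I$ have $c_i=x$. Let $\pi$ permute $\{1,\ldots,m\}$ at random in place $i$, and the whole of $\Omega_j$ at random in each other place. The image of a random element of $I$ is then uniform in $\Omega$ with probability $n_i/D$, and uniform in $\{c_i\le m\}$ otherwise. By \eqref{Perm},
\[
1-\frac\rho t\ \ge\ \frac{n_i}D\beta+\frac{D-n_i}D\beta'\ \ge\ \beta+\frac{\beta(1-\beta)}{kD}\ \ge\ \beta+\beta\omega\;.\qedhere
\]
\end{proof}

\begin{lemma}\label{Fill}
Let $L\subseteq E$, with $\dim L<\omega N/2$. If $\dim L+jt\le N-t^2$, then the sum $L+g_1T_O+\cdots+g_jT_O$ is direct for general $g_1,\ldots,g_j\in G$.
\end{lemma}
\begin{proof}
Let $a_l$ be the dimension of
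\begin{equation}\label{Int}
gT_O\cap(L+g_1T_O+\cdots+g_lT_O)
\end{equation}
for general $g,g_1,\ldots,g_l$. The sequence $a_l$ is nondecreasing and bounded by $t$. If the statement fails, then $a_{j-1}>0$, and so $a_l=a_{l+1}=:\rho>0$ for some $l<j+t$. Note that $d:=N-\dim L-lt>0$.

Adding a further general translate to the sum in \eqref{Int}, and then dropping an old one, does not change the intersection. So \eqref{Int} is a space $R_g$ that depends only on $g$. Write $v\in R_g$ as $v=v_0+\sum_iv_i$, with $v_0\in L$ and $v_i\in g_iT_O$. Exchanging the roles of $g$ and $g_i$, we see that $v_i\in R_{g_i}$. Fix general $g_1,\ldots,g_l$ and let $R:=L+\sum_iR_{g_i}$. Then $R$ contains $R_g$ for general $g$. By Lemma~\ref{Strict},
\[
(1-\beta)N=\dim R\le\dim L+l\rho\le\dim L+lt(1-\beta-\beta\omega)\;,
\]
that is, $(1-\beta)d+\beta\omega lt\le\beta\dim L$. This forces $\beta>0$. Since $1-\beta\ge\beta\omega$, it gives $\omega(N-\dim L)\le\dim L$, against the hypothesis.
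\end{proof}

The next lemma will replace many general constants by powers of a single one.

\begin{lemma}\label{Kron}
Let $F_1,\ldots,F_c,Q\in\C[u_1,\ldots,u_P,\gamma_1,\ldots,\gamma_c]$ have degrees less than $d$, and let $Q$ be a multiple of $\det(\partial F/\partial\gamma)$. Let $\Delta>(c+1)d^{c+1}$ be an integer. If the system $F=0$, $Q\ne0$ has a solution, then it has one with $u_l=z^{\Delta^l}$ for all $l$, for some $z\in\C$.
\end{lemma}
\begin{proof}
The variety given by $F=0$, $\gamma_0Q=1$ is nonempty and \'etale over $\C^P$. Let $W$ be one of its components. B\'ezout's inequality \cite{H} gives $\deg W\le d^{c+1}$. For $0\le i\le c$, the closure of the projection of $W$ to the coordinates $(u,\gamma_i)$ is a hypersurface of degree at most $\deg W$, whose equation involves $\gamma_i$. Let $R(u)$ be the product of the leading coefficients of these equations with respect to the $\gamma_i$. Over $\{R\ne0\}$ the projection of $W$ is finite and dominant, hence surjective. Since $\deg R<\Delta$, the substitution $u_l=z^{\Delta^l}$ keeps the monomials of $R$ distinct, so it does not annihilate $R$.
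\end{proof}

Finally, a large symmetry group forces the rank down.

\begin{lemma}\label{Symm}
If all $n_j$ equal $n$, then $\rk f\le2N\exp\left(-s(f)^2/(32kn^{12})\right)$ for all $f\ne0$.
\end{lemma}
\begin{proof}
Let $\mathfrak s:=\{X\in\mathfrak{sl}_n^{\oplus k}:Xf\in\C f\}$, which has dimension $s=s(f)$. We may assume $s>0$. Choose a place where the projection of $\mathfrak s$ has the largest dimension, pass to the kernel of that projection, and repeat until nothing is left. The successive dimensions are nonincreasing, are less than $n^2$, and add up to $s$. So they are equal on a run $J$ of at least $s/n^4$ places. Let $\mathfrak s'$ be the algebra at the start of the run. By dimensions, its projection to the places in $J$ is the direct sum of its projections to the single places in $J$.

The algebra $\mathfrak s'$ is algebraic, hence closed under Jordan decomposition. So its projection to each $j\in J$ contains some $Y_j\ne0$ that is semisimple or nilpotent. Shrink $J$ to $w\ge s/(2n^4)$ places where the $Y_j$ are of the same kind. For all scalars $a_j$ there is then an $X\in\mathfrak s$ of that kind, with $X_j=a_jY_j$ for $j\in J$.

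In the semisimple case take general $a_j$, and eigenbases of all the $X_j$. The support of $f$ lies in one eigenspace of $X$. On that support, the coordinates outside $J$ determine the eigenvalue of $Y_j$ for every $j\in J$. Since $Y_j$ is not scalar, the support has density at most $(1-1/n)^w$.

In the nilpotent case, give the vectors of a Jordan basis of a nilpotent matrix their $\mathfrak{sl}_2$-weights, so that the matrix raises weights. These lie in $[-n,n]$ and have mean zero. A tensor killed by $X$ is supported in nonnegative total weight. Fix Jordan bases for the $Y_j$, and cut $f$ into slices $f_c$, $c\in\prod_{j\in J}\Omega_j$. Let $J(c)$ be the set of places where $c$ has negative weight. By Hoeffding's inequality, $|J(c)|\ge w/(2n)$ except for a fraction at most $\exp(-w/(2n^2))$ of the slices. For each nonexceptional slice choose $X$ with $a_j=1$ on $J(c)$ and $a_j=0$ on $J\setminus J(c)$. In Jordan bases of the $X_j$, $j\notin J$, the slice $f_c$ is supported in weight at least $w/(2n)$. By Hoeffding's inequality again, its support has density at most $\exp(-w^2/(8kn^4))$.

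The rank of a tensor is at most the size of its support. As $w\le k$, both cases give $\rk f\le2N\exp(-w^2/(8kn^4))$.
\end{proof}

\section{On Configurations of Small Defect}\label{Rigid}

In this section we identify $\Omega_j$ with a subset of an $\F_2$-vector space $V_j$, $|V_j|\le4n_j$. It consists of the binary expansions of $0,\ldots,n_j-2$ and of one vector outside their span. No nonzero translation preserves $\Omega_j$. Choose $a$ with $n^{1/100}\le2^a<2n^{1/100}$, and let $V_j^0$ be the subspace formed by $0,\ldots,2^a-1$.

\begin{defn}
A \emph{block} is a coset of $V_j^0$ contained in $\Omega_j$. The block $V_j^0$ is \emph{reserved}, and the others are \emph{ordinary}. A \emph{cell} is a box whose sides are blocks, except for at most $e+1$ singletons. A point is \emph{plain} if all but at most $e$ of its factors are linear combinations of indicators of ordinary blocks. A cell $B$ is \emph{plain} if its sides are ordinary blocks, except for at most $e$ singletons.
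\end{defn}

Choose $b$ with $\Lambda\le2^b<2\Lambda$, and a linear map $(H,\eta,\eta'):\bigoplus_jV_j\to\F_2^b\times\F_2\times\F_2$ such that
\begin{itemize}
\item[(H1)] $H$ is injective on each $V_i\oplus V_j$;
\item[(H2)] $(H,\eta,\eta')$ is surjective on $\bigoplus_{j\in J}V_j^0$ whenever $|J|\ge k/2$;
\item[(H3)] $H$ vanishes at no more than $4N/\Lambda$ positions.
\end{itemize}
A random map fails these conditions with probabilities at most $64D^2/\Lambda$, $2^{k+3}\Lambda^{-4}$ and $1/2$, so the choice is possible. By (H2) and Remark~\ref{Degree}, we have the following property.
\begin{itemize}
\item[($*$)] A function of degree at most $e+1$ on a cell is zero, as soon as it vanishes on one fibre of $(H,\eta,\eta')$ in that cell.
\end{itemize}

We first decompose a sum of many constant terms, at a cost in defect that does not depend on their number.

\begin{lemma}\label{Supply}
Let $\mathcal B$ be a set of plain cells at mutual distance at least three. There is a configuration $Y$, with
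\[
\sigma(Y)=\sum_{B\in\mathcal B}1_B\;,\qquad|Y|\le4N/\Lambda+4\Lambda(|\mathcal B|+1)\;,
\]
such that $\df(Y\cup Z)\le\df Z+\dim\g$ for every configuration $Z$ of plain points.
\end{lemma}
\begin{proof}
Let $\chi$ run over the characters of $\Gamma:=\F_2^b\times\F_2$. Take the points $\chi\circ(H,\eta)$, and the points $-\left(\chi\circ(H,\eta')\right)1_B$ for $B\in\mathcal B$ and $\chi\ne1$. Their sum differs from $\sum_B1_B$ exactly on the set $K$ of positions $c$ such that $H(c)=0$ and just one of the conditions
\begin{equation}\label{Two}
\eta(c)=0\;;\qquad\qquad\eta'(c)=0\ \text{ and }\ c\in\textstyle\bigcup\mathcal B
\end{equation}
holds. We complete $Y$ with suitable multiples of $1_{\{c\}}$, $c\in K$. The bound on $|Y|$ follows from (H3).

Consider a relation of $Y\cup Z$. Grouping its components by these four kinds of points, write it as $F_0+\sum_BF_B+F_K+F_Z=0$. The function $F_K$ is supported in the star of $K$. The function $F_Z$ is supported in a union of cells, and has degree at most $e+1$ on every cell.

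We first bound the components in $F_0$. They have the form $(\chi\circ(H,\eta))\ell_\chi$, with $\ell_\chi$ of degree at most one. They are determined by the functions $\ell^\psi:=\sum_\chi\chi(\psi)\ell_\chi$, $\psi\in\Gamma$, and $F_0=\ell^\psi$ where $(H,\eta)=\psi$. Look at a cell with at least $k-2$ reserved sides. There all the $F_B$ and $F_Z$ vanish, and the positions of $K$ in its star have $(H,\eta)=0$. Let $c$ be a position of this cell with $(H,\eta)(c)=\psi\ne0$. Then $\ell^\psi(c)=0$, unless $\psi=(H,\eta)(v)$ for some $j$ and some nonzero $v\in V_j$, and $c_j$ lies in
\[
S_\psi:=\Omega_j\cap(\Omega_j+v)\subsetneq\Omega_j\;.
\]
By (H1), $\psi$ determines $(j,v)$. If there is no such pair, set $j:=1$ and $S_\psi:=\emptyset$. Apply ($*$) to the cells with a side $\{x\}$, $x\notin S_\psi$, in place $j$, an arbitrary singleton in one other place, and reserved sides elsewhere. It follows that $\ell^\psi$ depends only on $c_j$, and vanishes for $c_j\notin S_\psi$. Hence the components in $F_0$ vary in a space of dimension at most
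\[
D+\sum_{\psi\ne0}|S_\psi|=D+\sum_jn_j(n_j-1)=\dim\g\;.
\]
It remains to show that, if they vanish, then so do all components at points of $Y$.

Fix $B\in\mathcal B$, and let $C$ be either $B$ or one of its sheets. The other functions $F_{B'}$ vanish on $C$. On $C$ we can write
\[
F_B+F_Z=\sum_\chi\left(\chi\circ(H,\eta')\right)\ell'_\chi\;,
\]
where $\ell'_1=F_Z$, the other summands are the components in $F_B$, and every $\ell'_\chi$ has degree at most $e+1$. We claim that for each value $\psi$ of $(H,\eta')$ there is a value of $\eta$ such that the corresponding fibre in $C$ misses the star of $K$.

Indeed, a position $c\in C$ with $(H,\eta')(c)=\psi$ lies in that star only if $c+v\in K$, where $v\in\bigcup_jV_j$ and $H(v)=H(c)$. By (H1), $v$ is determined by $\psi$, if it exists. The coset $C+v$ is either contained in $B$ or disjoint from it, and it misses the other cells of $\mathcal B$. So the second condition in \eqref{Two} holds for all of these $c+v$ or for none. Choose $\eta(c)$ so that the first condition has the same truth value at $c+v$. Then $c+v\notin K$, which proves the claim.

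By ($*$), $\sum_\chi\chi(\psi)\ell'_\chi=0$ on $C$ for every $\psi$. Hence all the $\ell'_\chi$ vanish, and so do the components in $F_B$.

We are left with $F_K+F_Z=0$. A fibre on which $H$ takes a value outside $\bigcup_jH(V_j)$ misses the star of $K$. So ($*$) gives $F_Z=0$ on every cell, and therefore $F_K=0$. By (H1) the positions of $K$ have disjoint stars, so the components in $F_K$ vanish as well.
\end{proof}

Next we prepare the pattern of an arithmetic gate. Let $q:=2^{400}$. In each place $j$ we take an alphabet with two sorts of letters. The \emph{anchors} are the elements of $W_j$, where $W_j:=\F_2^{400}$ for $j\ne3$ and $W_3:=\{0\}$. The \emph{guests} are two further letters $\alpha_j,\alpha'_j$, distinct except that $\alpha_2=\alpha'_2$. Let $\alpha,\alpha'$ be the words $(\alpha_j)_j$, $(\alpha'_j)_j$.

\begin{lemma}\label{Pattern}
The letters can be labelled in an $\F_2$-vector space $\Gamma$, with $|\Gamma|\le q^k$ and linearly on each $W_j$, so that $\lambda(\alpha)=\lambda(\alpha')=0$ and the following hold. Call \emph{lower words} the words other than $\alpha,\alpha'$ with label zero.
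\begin{itemize}
\item[(P1)] A lower word has at most $e$ guests.
\item[(P2)] Two distinct lower words differ in at least five places where at least one of them has an anchor.
\item[(P3)] The labels of the anchors in any $k-2$ places span $\Gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Take the direct sum of the $W_j$ and of a vector space with the guests as a basis, and identify a word with the sum of its letters. Let $\lambda$ be a random linear map that kills $\alpha$ and $\alpha'$, with target of size $q^{k-\lfloor e/2\rfloor}$. A vector outside $\langle\alpha,\alpha'\rangle$ is killed with probability $1/|\Gamma|$. This applies to the words other than $\alpha,\alpha'$ with more than $e$ guests, which are at most $3^kq^{k-e-1}$. So (P1) fails with probability at most $3^kq^{-k/200}=(3/4)^k$. It also applies to the difference of two distinct words with at most $e$ guests each. Condition (P2) forbids at most $4^k(kq)^4$ such differences, far fewer than $|\Gamma|$. Finally, (P3) fails with probability at most $k^2|\Gamma|/q^{k-3}$. The three probabilities tend to zero as $k$ grows.
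\end{proof}

We fix such a labelling. By (P2), $\lambda_j$ is injective on $W_j$. By (P3), for $i=1,2$ we can fix a lower word $\tau_i$ whose only guest is $\alpha_i$.

\begin{prop}\label{Circuit}
Let $x_1(y),\ldots,x_J(y)$ be tensor products of vectors whose entries are, up to sign, nonconstant monomials in $y=(y_1,\ldots,y_\nu)$. Suppose that $J\le n^{0.8k}$, and that all these monomials can be computed from $y$ with at most $n^{0.8k}$ multiplications in total. Then there is a family $Z(y)$ of tensor products of vectors that are polynomial in $y$, such that $Z(0)$ is a configuration and
\[
\sigma(Z(y))=\sum_ix_i(y)\;,\qquad\df Z(0)\le\dim\g+\nu\;,\qquad J\le|Z|\le5N/\Lambda\;.
\]
\end{prop}
\begin{proof}
The family is assembled from \emph{gates}. To place a gate, we choose in each place distinct ordinary blocks, one for each anchor and one \emph{spare}. The vector of an anchor is the indicator of its block. The \emph{home} of the gate is the box whose sides are the unions of the anchor blocks. Once vectors are also given to the guests, \eqref{Orbit} defines the \emph{main points} of the gate, and expresses their sum as a sum over $\alpha$, $\alpha'$ and the lower words. Guests whose vector is not specified get the vector zero, and the words that contain them are ignored.

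\smallskip\emph{The circuit.}
For each $x_i$ take an \emph{output gate}, in which $\alpha_j$ carries the $j$-th factor of $x_i$. The word $\alpha$ contributes $x_i$. Expand in coordinates the guests of the lower words that have any. By (P1), we get terms $\kappa1_B$, where $B$ is a plain cell and $\kappa$ is a product of at least one and at most $e$ of the given entries. We call them the \emph{unwanted terms}. There are at most $J(q+2)^kn^{e+2}\le n^{0.82k}$ of them.

We cancel them by an acyclic circuit with four more kinds of gates. Each of these has one or two \emph{signals}, attached to places, and emits their product. An \emph{input gate} has a variable $y_i$ as its signal, in place $1$. In the other gates each signal is the opposite of a value emitted by another gate. A \emph{relay} has one signal, in place $1$. A \emph{product gate} has two, in places $1$ and $2$. A \emph{fork} has one, in place $2$; it is the only gate that emits twice, and it always emits to two relays.

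Use forks to copy values and relays to adjust signs. We obtain a circuit with at most one input gate for each variable, and with a final relay emitting $-\kappa$ for each unwanted term $\kappa1_B$. Every other emission is received exactly once. There are at most $n^{0.9k}$ gates in all, and all signals vanish at $y=0$.

\smallskip\emph{Placing the gates.}
We place the output gates first. We place every other gate after those it emits to, and the two relays of a fork consecutively. Each emission has a \emph{target} cell. For a final relay, it is the cell of the unwanted term. For an emission received in place $i$, it is the cell $B(\tau_i)$ of the receiving gate, defined as follows.

In a gate of the circuit, $\alpha_j$ carries the indicator of the $j$-th side of the target, multiplied by the signal in place $j$ if there is one. In a fork, the guests $\alpha'_j$ are treated likewise with the second target. This is consistent in place $2$, provided that the two relays have the same anchor blocks there, which we require. Each lower word $c$ then contributes $\kappa(c)1_{B(c)}$, where $B(c)$ is a plain cell and $\kappa(c)$ is the product of the signals carried by the guests of $c$.

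The \emph{hull} of a gate is the smallest box that contains its home, its targets and the product of its spare blocks. Each side of a hull meets at most $q+3$ blocks. We choose the blocks of each gate disjoint from the sides of its targets, and so that
\begin{equation}\label{Far}
\text{its home is at distance at least $e+4$ from all earlier hulls.}
\end{equation}
This is possible. In each place other than $2$, choose the blocks at random among the at least $n^{0.98}$ available ones. A given hull violates \eqref{Far} with probability at most
\[
2^k\left((q+3)^2n^{-0.98}\right)^{k-e-4}\le n^{-0.95k}\;.
\]

\smallskip\emph{The sum.}
In the gates of the circuit, the words $\alpha,\alpha'$ cancel the unwanted terms, and the terms of the words $\tau_i$ through which signals are received. Let $c$ be any other lower word of such a gate that carries a signal. This includes $\tau_1$ in an input gate. Let $B'(c)$ be obtained from $B(c)$ by replacing one anchor block with the spare block. We do this in place $3$ if $c$ has only one guest, and in any place with an anchor otherwise. We add to the gate the \emph{auxiliary point}
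\[
1_{B'(c)}-\kappa(c)1_{B(c)}\;.
\]
It has rank one, because the two cells differ in only one side.

Let $Z'(y)$ consist of all main and auxiliary points. Then
\[
\sigma(Z'(y))=\sum_ix_i(y)+\sum_{B\in\mathcal B}1_B\;,
\]
where $\mathcal B$ consists of the cells $B'(c)$ and of the cells of the lower words with constant contribution. These cells are plain. They are at mutual distance at least three, by (P2) within a gate, and by (P1) and \eqref{Far} for different gates. The points of $Z'(0)$ are plain, and each is supported in the hull of its gate.

Take $Y$ from Lemma~\ref{Supply} and set $Z(y):=Z'(y)\cup(-Y)$. The sum is as required, and $J\le|Z|\le4N/\Lambda+n^{0.91k}\le 5N/\Lambda$. It remains to prove that $\df Z'(0)\le\nu$.

\smallskip\emph{The defect.}
Fix a gate, and consider the relations of $Z'(0)$ whose components vanish at all gates placed later. It suffices to show that their components at this gate vanish, except that for an input gate they may vary in a space of dimension one.

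By \eqref{Far}, the components at earlier gates vanish on the star of the home. The star of a cell $B'(c)$ of this gate misses the home, because at least two sides of $B'(c)$ are disjoint from those of the home. So by (P3) we can apply Remark~\ref{Sheets} to the main points. We get functions $\Phi_{j,x}$, and $\Phi_{j,x}(\gamma)=0$ whenever the argument $\gamma$ occurs at a position of the sheet outside the stars of the $B'(c)$.

The star of $B'(c)$ meets a sheet only if $c$ has a single guest $\alpha_i$, with $i\in\{1,2\}$ the place of a signal. It then meets only sheets $(3,x)$ and $(i,x)$.

In a sheet $(3,x)$, it covers only positions whose anchors agree with those of $c$ outside the places $i$ and $3$. There the argument is $\lambda_i(\alpha_i)$ plus the label of the anchor in place $i$. Given $\gamma$, choose anchors in places $i=1,2$ with labels different from $\gamma+\lambda_i(\alpha_i)$. By (P3) they can be completed to a position with argument $\gamma$, and that position is not covered. Hence $\Phi_{3,x}=0$.

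In a sheet $(i,x)$, it covers only positions of $B(c)$. There the argument is $\lambda_i(\alpha_i)$, and $x$ lies in the $i$-th side of the target. The same argument occurs on $B(\tau_i)$, which is not covered unless the gate is an input gate. So all the $\Phi_{j,x}$ vanish for the other gates.

For an input gate only the values $\Phi_{1,x}(\lambda_1(\alpha_1))$ remain, with $x$ in the first side of the target. They are cancelled on $B(\tau_1)$ by a tangent vector at $1_{B'(\tau_1)}$. On $B(\tau_1)$ such a vector depends only on the third coordinate. So these values do not depend on $x$, and one parameter is left.

Once the components at the main points vanish, so do those at the auxiliary points. Indeed, the stars of the cells $B'(c)$ are disjoint from one another and from the stars of the earlier hulls.
\end{proof}

\section{Decomposition in the Expected Number of Summands}

\begin{prop}\label{Decomp}
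If \eqref{Range} holds, then every nonzero $f\in E$ has rank at most
\[
r:=\left\lceil\frac{N+s(f)+2}D\right\rceil\;.
\]
\end{prop}
\begin{proof}
\emph{Large configurations with short sums.}
Choose a power of two $m$ with $n^{1/4}\le m<2n^{1/4}$, and regard $\{1,\ldots,m\}$ as an $\F_2$-vector space $V$. Take a field $\F$ of characteristic two with $km\le|\F|\le2km$, distinct $t_1,\ldots,t_k\in\F$, and an $\F_2$-linear surjection $\pi:\F\to V$. The space
\[
\mathcal C:=\left\{\left(\pi(a+bt_j)\right)_j:a,b\in\F\right\}\subset V^k
\]
surjects onto every pair of coordinates. Apply Remark~\ref{Fourier} to the quotient map $V^k\to V^k/\mathcal C$ and the first $m$ basis vectors in each place. We get a configuration $O$, which has defect zero by Remark~\ref{Sheets}. Its size $o$ lies between $n^{0.249k}$ and $n^{0.251k}$, while $\sigma(O)=1_{\mathcal C}$ is a sum of at most $\Lambda$ points.

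Let $\mu:=\lceil N/o\rceil+o$, so that $(oD)^2+D\le\mu\le n^{0.76k}$. Consider
\begin{itemize}
\item $\lceil N/o\rceil$ copies of $O$, in each of which the basis vectors are replaced by indeterminate vectors, and $o$ single indeterminate points; we call these $\mu$ families $O_1,\ldots,O_\mu$;
\item indeterminate points $x_1,\ldots,x_\mu$;
\item a sum $h$ of $\mu+D^2$ further indeterminate points.
\end{itemize}
Let $u=(u_1,\ldots,u_P)$ list the entries of all the indeterminate vectors; we have $P\le n^{0.78k}$. The tensors $\Psi_i:=\sigma(O_i)$, $x_i$ and $h$ are homogeneous of degree $k$ in $u$. Altogether they are sums of at most $n^{0.77k}$ tensor products of indeterminate vectors.

\smallskip\emph{Computing the constants.}
Let $\Delta:=2^{D^4}$ and $M:=\sum_{l=1}^P\Delta^l$. Take variables $\varepsilon,\zeta,y_1,\ldots,y_\mu$, and set
\[
U_l:=\varepsilon^{M-\Delta^l}\zeta^{\Delta^l}\;.
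\]
All the $U_l$ can be computed with $O(PD^4)$ multiplications, by repeated squaring and by forming the initial and final partial products of the $\varepsilon^{\Delta^l}$. So Proposition~\ref{Circuit} gives a family $Z$ with
\begin{equation}\label{SumZ}
\sigma(Z)=\sum_iy_i\left(\varepsilon x_i(U)-\Psi_i(U)\right)+\varepsilon^2h(U)\;,
\end{equation}
and we can choose a subspace $L\subseteq T_{Z(0)}$ of dimension $|Z|D-\dim\g-\mu-2$.

Since $0\le r-|Z|\le N$, there is a set $I$ of indices with $\sum_{i\in I}|O_i|=r-|Z|$. Let $w_i:=x_i$ for $i\in I$, and $w_i:=-\Psi_i$ for $i\notin I$.

\smallskip\emph{Spanning.}
We have $\dim L\le5ND/\Lambda$. By Remark~\ref{Borel}, after replacing $f$ with a general translate we may assume $L\cap\g f=0$. The dimensions of $L$, of $\g f$ and of the $T_{O_i(u)}$, $i\in I$, add up for general $u$ to
\[
rD-s(f)-2-\mu\;.
\]
This number is at least $N-\mu$, and less than $N-\mu+D\le N-(oD)^2$. Apply Lemma~\ref{Fill} first to the single points, and then to the copies of $O$. In both applications the fixed subspace has dimension at most $6ND/\Lambda<\omega N/2$. It follows that for general $u$ the sum of all these spaces is direct, so it has codimension at most $\mu$.

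The $\mu$ tensors $w_i$ vary independently of that sum and of one another, each in an irreducible set that spans $E$. Therefore, for general $u$,
\begin{equation}\label{Span}
L+\sum_{i\in I}T_{O_i(u)}+\langle w_1(u),\ldots,w_\mu(u)\rangle+\g f=E\;.
\end{equation}

\smallskip\emph{The limit equation.}
Let $\Theta(u)$ be the matrix whose columns are a basis of $L$, the $w_i(u)$, and the tensors obtained from a point of some $O_i(u)$, $i\in I$, by replacing one factor with a basis vector. Its entries have degree at most $k$. Consider the equation
\begin{equation}\label{Limit}
h(u)+\Theta(u)\xi=gf\;,\qquad g\in G\;,
\end{equation}
and let $\theta_i$ be the entry of $\xi$ that multiplies $w_i$. Call a solution \emph{good} if $\theta_i\ne0$ for all $i\in I$, and the differential of the equation with respect to $(\xi,g)$ is surjective.

A good solution exists for some $u$. Indeed, fix the variables that do not occur in $h$ so that \eqref{Span} holds. The image of $\Theta$ then has codimension $c\le D^2$. So $f$ is the sum of an element of that image and of at most $c$ points. With at most $\mu$ more points, multiples of the $x_i$, we can make $\theta_i=1$ for $i\in I$. Take $h$ to be the sum of all these points, and $g=1$.

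At this solution choose a nonzero minor $\delta(u)$ of $\Theta$ of size $N-c$, and freeze the entries of $\xi$ outside its columns. Cramer's rule expresses the other entries as fractions with denominator $\delta$. It reduces \eqref{Limit} to $c$ polynomial equations $F(u,g)=0$, of degree at most $k(N+1)$. Choose $c$ entries $\gamma$ of $g$ with $\det(\partial F/\partial\gamma)\ne0$ at the solution, and freeze the others. The polynomial
\[
Q:=\delta\cdot\det(\partial F/\partial\gamma)\cdot\prod_j\det g_j\cdot\prod_{i\in I}(\delta\theta_i)
\]
has degree less than $N^3$, and every solution of $F=0$, $Q\ne0$ gives a good solution of \eqref{Limit}. Since $N\le2^D$, we have $(c+1)N^{3(c+1)}<\Delta$. By Lemma~\ref{Kron}, there is a good solution with $u_l=z^{\Delta^l}$ for all $l$. We fix these $z$ and $u$.

\smallskip\emph{Leaving the limit.}
Substitute $\zeta=z\varepsilon$, so that $U=\varepsilon^Mu$. Substitute also $y_i=\varepsilon\theta_i$ for $i\in I$, and $y_i=\varepsilon^2\theta_i$ for $i\notin I$. Add to $Z$ the families $\varepsilon^{kM+1}\theta_iO_i(u)$, $i\in I$. We now have $r$ tensors of rank at most one. By \eqref{SumZ}, their sum is
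\[
\varepsilon^{kM+2}\Big(h(u)+\sum_i\theta_iw_i(u)+O(\varepsilon)\Big)\;.
\]
Add $\varepsilon^{kM+2}$ times an unknown vector to each factor of each member of $Z$. Add $\varepsilon$ times an unknown vector to each factor of each member of $O_i(u)$, $i\in I$. Denote all these vectors by $v$. The sum becomes $\varepsilon^{kM+2}S(\varepsilon,\theta,v)$, where $S$ is polynomial and
\[
S(0,\theta,v)=h(u)+\sum_i\theta_iw_i(u)+\phi_0(v)+\sum_{i\in I}\theta_i\phi_i(v)\;.
\]
Here $\phi_0$ and the $\phi_i$ are linear maps in disjoint sets of variables. The image of $\phi_0$ is $T_{Z(0)}\supseteq L$, and that of $\phi_i$ is spanned by the columns of $\Theta$ that come from the points of $O_i$.

The good solution therefore gives a zero of $S(0,\theta,v)-gf$ at which the differential with respect to $(\theta,v,g)$ is surjective. By the implicit function theorem, $S(\varepsilon,\theta,v)=gf$ has a solution with $\varepsilon\ne0$ and $g\in G$. Hence $\rk f=\rk gf\le r$.
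\end{proof}

\begin{prop}\label{Bound}
With $k_0,n_0$ sufficiently large, the following hold.
\begin{enumerate}
\item Let $k\ge k_0$, and let $n$ be large with respect to $k$. Every nonzero $f\in(\C^n)^{\otimes k}$ with $s(f)\le D/k^k-3$ has rank at most $\rgen=\lceil N/D\rceil$. This applies, in particular, to every $f$ with finite stabilizer.
\item Let $k\ge k_0$ be fixed and $n\to\infty$. Then \eqref{Exact} holds in the format $a\times n\times\cdots\times n$ of order $k$, for all but $n^{2+o(1)}$ integers $a\in[n,n^3]$.
\item Let $n\ge n_0$. In $(\C^n)^{\otimes k}$ we have $\rmax\le\lceil N/D\rceil+1$ for all $k\ge n^{11}$, and
\[
\rmax=\rgen=\left\lceil\frac{n^k}{kn-k+1}\right\rceil
\]
for a set of orders $k$ of lower density greater than $1/4$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $d:=D\lceil N/D\rceil-N$. By Proposition~\ref{Decomp}, $\rk f\le\lceil N/D\rceil$ whenever $s(f)+2\le d$.

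(1) We have $(kn)^k=DQ+(k-1)^k$, where $Q:=\sum_{i<k}(kn)^i(k-1)^{k-1-i}$ is prime to $k$. So $Q/k^k$ is at distance at least $k^{-k}$ from the integers, and $d\ge D/k^k-1$. This gives the bound on the rank. A general tensor of these formats has finite stabilizer, so $\rgen=\lceil N/D\rceil$.

(2) The rank of $f$ is the least number of rank one tensors whose span contains the slices of $f$ along the first place. Hence $\rmax$ is attained by some $f$ whose $a$ slices are independent. An element of the stabilizer of such an $f$ is determined by its last $k-1$ components, so $s(f)+2\le kn^2$.

Write $D=a+D'$, with $D':=(k-1)(n-1)$. Then $d\equiv D'n^{k-1}\pmod D$. If $d<kn^2$, then $D$ divides one of the positive integers $D'n^{k-1}-i$, $0\le i<kn^2$. Each of them has $n^{o(1)}$ divisors.

(3) Let $f$ have maximum rank. Since $\rk f\ge N/D$, Lemma~\ref{Symm} gives
\[
s(f)\le6n^6\sqrt{k\log(2D)}\;.
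\]
For $k\ge n^{11}$ this implies $s(f)+2\le D$, which proves the first assertion.

Now fix $n$ and let $x\to\infty$. Consider the orders $k\in(x^{0.999},x]$ for which $D=k(n-1)+1$ has a prime factor $p\in(x^{0.76},x^{0.99}]$. Such a factor is unique. By Mertens' theorem there are $(\log(99/76)+o(1))x$ of these orders, and $\log(99/76)>1/4$. The desired equality holds for those with $d\ge x^{0.51}$, so it suffices to show that only $o(x)$ of them have $d<x^{0.51}$.

For such an order write $D=pa$, so that $x^{0.009}<a\le nx^{0.24}$. Fermat's little theorem gives
\[
(-d)^{n-1}\equiv n^{k(n-1)}=n^{pa-1}\equiv n^{a-1}\pmod p\;.
\]
For large $x$ the integer $n^{a-1}-(-d)^{n-1}$ is nonzero and at most $n^a$ in absolute value. So it has at most $a$ prime factors greater than $n$. The number of possible triples $(a,d,p)$ is therefore $O(x^{0.24+0.51+0.24})=o(x)$.
\end{proof}

\begin{thebibliography}{15}

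\bibitem{A}
{\AA}dlandsvik, Bj{\o}rn.
\newblock Joins and higher secant varieties.
\newblock {\em Math. Scand.}, \textbf{61} (1987) 213--222.

\bibitem{BT}
Blekherman, Grigoriy and Teitler, Zach.
\newblock On maximum, typical and generic ranks.
\newblock {\em Math. Ann.}, \textbf{362} (2015) 1021--1031.

\bibitem{BC}
Blomenhofer, Alexander Taveira and Casarotti, Alex.
\newblock Nondefectivity of invariant secant varieties.
\newblock arXiv:2312.12335.

\bibitem{BS}
Brosch, Daniel and Shapiro, Boris.
\newblock A uniform bound for sums of powers of complex forms.
\newblock arXiv:2612.09441.

\bibitem{BFZ}
Bruzda, Wojciech, Friedland, Shmuel and \.Zyczkowski, Karol.
\newblock Tensor rank and entanglement of pure quantum states.
\newblock arXiv:1912.06854.

\bibitem{BHMT}
Buczy\'nski, Jaros{\l}aw, Han, Kangjin, Mella, Massimiliano and Teitler, Zach.
\newblock On the locus of points of high rank.
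\newblock {\em Eur. J. Math.}, \textbf{4} (2018) 113--136.

\bibitem{BM}
Buczy\'nski, Jaros{\l}aw and Micha{\l}ek, Mateusz.
\newblock The asymptotics of maximal rank of three-way tensors.
\newblock arXiv:2611.34052.

\bibitem{BuT}
Buczy\'nski, Jaros{\l}aw and Teitler, Zach.
\newblock Some examples of forms of high rank.
\newblock arXiv:1503.08253.

\bibitem{D1}
De Paris, Alessandro.
\newblock Every ternary quintic is a sum of ten fifth powers.
\newblock arXiv:1409.7643.

\bibitem{D2}
De Paris, Alessandro.
\newblock The asymptotic leading term for maximum rank of ternary forms of a given degree.
\newblock {\em Linear Algebra Appl.}, \textbf{500} (2016) 15--29.

\bibitem{H}
Heintz, Joos.
\newblock Definability and fast quantifier elimination in algebraically closed fields.
\newblock {\em Theoret. Comput. Sci.}, \textbf{24} (1983) 239--277.

\bibitem{K}
Koiran, Pascal.
\newblock Randomized and deterministic algorithms for the dimension of algebraic varieties.
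\newblock In {\em Proc. 38th IEEE Symposium on Foundations of Computer Science} (1997) 36--45.

\bibitem{M}
Mn\"ev, Nikolai E.
\newblock The universality theorems on the classification problem of configuration varieties and convex polytopes varieties.
\newblock In Lecture Notes in Mathematics, vol.~1346, Springer (1988) 527--543.

\bibitem{S}
Shitov, Yaroslav.
\newblock How hard is the tensor rank?
\newblock arXiv:1611.01559.

\end{thebibliography}
\end{document}
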